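# Optimal Misclassification Proportion in Stochastic Block Model with Sublinear Memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the stochastic block model, the statistically optimal accuracy can be far better than that of every known practical algorithm. Message passing is conjectured to mark the limit of feasible computation. We prove this, with no complexity assumption, when the scarce resource is memory. An algorithm may scan a randomly ordered edge list repeatedly and compute for unlimited time, provided that its memory times its number of passes is of smaller order than the size of the network. For a fixed number of communities, bounded signal-to-noise ratio and any diverging degree, we determine the optimal misclassification proportion of such algorithms exactly. It is the value predicted by state evolution. In particular, they cannot beat a trivial guess below the Kesten–Stigum threshold. The lower bound at this threshold extends to polynomially many communities, where the minimax risk is exponentially small.

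## 1 Introduction

Community detection asks for the hidden labels of the nodes of a network. Consider the stochastic block model (SBM) with $k$ communities, edge probability $a/n$ within communities and $b/n$ between them. Zhang and Zhou [27] found the minimax misclassification proportion, which vanishes once $(a-b)^2/(ak\log k)\to\infty$. Gao, Ma, Zhang and Zhou [15] asked whether a feasible algorithm can reach the optimum, and gave one when $a\asymp b$ and $(a-b)^2/(ak^3\log k)\to\infty$. Ding et al. [11] have since replaced $k^3$ by $k^2$.

The remaining factor of $k$ is believed to be real. Decelle et al. [9] predicted that feasible algorithms do no better than message passing. In particular, they should learn nothing below the Kesten–Stigum (KS) threshold, where exhaustive search may be nearly perfect.

The sharp evidence for this prediction concerns estimators of a prescribed form. Low-degree polynomials fail below the KS threshold [16, 24, 7]. In rank-one estimation with Gaussian noise they cannot beat message passing [21, 18], up to degree $o(n)$ [14]. First-order methods with a bounded number of iterations cannot beat it either [6, 22]. Passing from polynomials to general algorithms requires a conjecture [12], and a general conjecture of this kind has been refuted [19].

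Communication complexity gives lower bounds that do not restrict the form of the estimator. It has been applied to distributed estimation [26, 5, 3], planted problems [23], tensor PCA [13] and cuts in graph streams [17]. Algorithms for the SBM with limited memory appear in [25]. To our knowledge, no earlier result of this type identifies the KS threshold or the exact optimal error for algorithms with enough memory to store a labeling.

This paper does both. The size of the network in bits is of order $\mathcal N=nd\log(n/d)$, where $d$ is the average degree. We show that an algorithm whose memory times number of passes is $o(\mathcal N)$ cannot beat the message passing error $\ell_\star$. A budget slightly above $n\log n$ attains $\ell_\star$, with $o(n)$ labeled nodes used to break symmetry in exceptional models. A budget of order $\mathcal N$ stores the network and attains the Bayes error. Thus nothing is gained between these two budgets. For growing $k$ below the KS threshold, a budget of $\mathcal N/k^C$ does not even beat chance.

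The proof splits the edges among many players who communicate in public. Two quantities then control each other. The first measures how well the transcript predicts each label from the preceding labels. The second is the information it carries about one node when all other labels are known. A player cannot cheaply describe how its edges correlate with the unpredictable part of the labels, so the second quantity is bounded by the first. A central limit theorem bounds the first by the state evolution map applied to the second. Since no message can cause a jump, the protocol never passes the first stable fixed point of that map.

Several tools are classical: the simulation of streaming algorithms by protocols [2], the fact that public discussion does not increase conditional mutual information [1], conditional scores of transcripts [3], tangent sequences [8], and McLeish's product [20]. The main new step is Lemma 2.

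Section 2 defines the model and the algorithms. Section 3 states the results, Section 4 discusses them, and Section 5 contains the proofs.

We write $|\cdot|$ and $|\cdot|_1$ for the Euclidean and $\ell_1$ norms, $\|\cdot\|$ for the operator norm, and $\preceq$ for the semidefinite order. The basis vectors are $e_s$ and the all-ones vector is $\mathbf 1$. Laws on $[k]$ are treated as vectors. Mutual information is $I$, relative entropy is $\mathrm{KL}$, and $\mathrm{kl}(q,p)$ is its Bernoulli version. The letters $C,c$ denote positive absolute constants that may vary.

## 2 Problem formulation and methodology

### 2.1 The model

Let $k\ge2$. The labels $\sigma_1,\dots,\sigma_n$ are independent with law $\pi$ on $[k]$, where every $\pi_s>0$. Given $\sigma$, the entries $A_{vw}=A_{wv}$, $v<w$, are independent Bernoulli variables with means $B_{\sigma_v\sigma_w}$, where

$$B_{st}=p+\sqrt{p(1-p)/n}\;H_{st},\qquad p\le \tfrac12,\qquad d=np\to\infty .$$

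Here $H$ is symmetric, with columns $h_1,\dots,h_k$. The degree $d$ may diverge arbitrarily slowly. Put $Y_{vw}=(A_{vw}-p)/\sqrt{d(1-p)}$ for $v\ne w$, $Y_{vv}=0$, and $\mathcal N=nd\log(1/p)$. The loss is

$$\ell(\hat\sigma,\sigma)=\min_{\phi\in S_k}\frac1n\sum_v\mathbf 1\{\phi(\hat\sigma_v)\ne\sigma_v\}.$$

The *planted partition model* has uniform $\pi$, $B_{ss}=a/n$ and $B_{st}=b/n$ for $s\ne t$. In this case we take

$$d=\frac{a+(k-1)b}{k},\qquad \lambda=\frac{(a-b)^2}{k^2d(1-p)},\qquad H=\pm\sqrt\lambda\,kP,$$

where $P$ is the projection onto $\mathbf 1^\perp$. The KS threshold is $\lambda=1$.

### 2.2 Algorithms with limited memory

The edges are listed once and for all in a uniformly random order. An algorithm makes a prescribed number of passes over the list. In pass $j$ it has $S_j$ bits of working memory. After each edge, the memory is updated by an arbitrary function of its contents, the edge, and the final contents of all earlier passes. The output $\hat\sigma$ is an arbitrary function of the final contents of all passes.

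These functions may depend on the model parameters, on independent random bits, and on the true labels of nodes $1,\dots,n_0$. The unsupervised case is $n_0=0$. The *cost* of the algorithm is $M=\sum_jS_j$. Running time is not restricted.

### 2.3 State evolution

For a $k\times k$ matrix $\Gamma\succeq0$, draw $\varsigma\sim\pi$ and observe $O=\Gamma h_\varsigma+Z$, with $Z\sim N(0,\Gamma)$ independent. The posterior $\nu_\Gamma$ of $\varsigma$ satisfies

$$\nu_{\Gamma,s}\propto\pi_s e^{\langle h_s,O\rangle-h_s^\top\Gamma h_s/2}\propto\pi_s e^{\langle\Delta_s,Z\rangle-\Delta_s^\top\Gamma\Delta_s/2},\qquad \Delta_s=h_s-h_\varsigma. \tag{1}$$

Define

$$\Psi(\Gamma)=\mathbb E\,\nu_\Gamma\nu_\Gamma^\top,\qquad \mathrm{err}(\Gamma)=1-\mathbb E\max_s\nu_{\Gamma,s}.$$

Both maps are continuous. Independent observations with matrices $\Gamma$ and $\Gamma'$ are equivalent to one with matrix $\Gamma+\Gamma'$. Hence $\Psi$ is nondecreasing and $\mathrm{err}$ is nonincreasing. Also $\Psi(\Gamma)\mathbf 1=\pi$ and $\pi\pi^\top\preceq\Psi(\Gamma)\preceq\operatorname{diag}\pi$.

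The state evolution of message passing [4, 10], with a fraction $\epsilon$ of labeled nodes, is

$$\Gamma_0=\pi\pi^\top,\qquad \Gamma_{j+1}=\epsilon\operatorname{diag}\pi+(1-\epsilon)\Psi(\Gamma_j). \tag{2}$$

It increases to a limit $\Gamma^\epsilon$, which is nondecreasing in $\epsilon$. Our benchmark is

$$\ell_\star=\lim_{\epsilon\downarrow0}\mathrm{err}(\Gamma^\epsilon).$$

### 2.4 A refinement algorithm

The following scheme iterates the leave-out refinement of [15], with soft votes and with groups in place of single nodes.

**Algorithm 1.** Choose integers $g>r\ge1$ and let $n_0=\lfloor\epsilon n\rfloor$. Split the nodes into $g$ groups by their residues modulo $g$. For a set $J$ of groups, let $V_J$ be the set of nodes outside them.

1. Set $y_v^{0,J}=\pi$ for $|J|=r$ and $v\in V_J$.
2. For $j=0,\dots,r-1$, make one pass. For every $J$ with $|J|=r-j-1$ and every $v\in V_J$, let $J'$ be $J$ together with the group of $v$, and compute
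$$O_v=\sum_{w\in V_{J'}}Y_{vw}\,y_w^{j,J'},\qquad y_{v,s}^{j+1,J}\propto\pi_s e^{\langle h_s,O_v\rangle-h_s^\top\Gamma_jh_s/2}.$$
If $v\le n_0$, use $e_{\sigma_v}$ instead. Round the entries to multiples of $1/n$.
3. Add independent uniform $[0,1/r]$ variables to the entries of $y_v^{r,\varnothing}$, and let $\hat\sigma_v$ be the index of the largest.

For fixed $k$ the cost is $O(rg^rn\log n)$.

## 3 Theoretical properties

The main result is the following lower bound.

**Theorem 1.** *Fix $k$, $\pi$ and $H$, and let $d\to\infty$. Every algorithm with cost $M=o(\mathcal N)$ and $n_0=o(n)$ satisfies, for each $\eta>0$,*

$$\mathbb P\{\ell(\hat\sigma,\sigma)<\ell_\star-\eta\}\to0 .$$

The bound is attained at a nearly linear cost. Note that $\mathcal N/(n\log n)\to\infty$ whenever $d\to\infty$.

**Theorem 2.** *In the same setting, let $\omega_n\to\infty$. With suitable parameters, Algorithm 1 has cost at most $\omega_nn\log n$, uses $n_0=o(n)$ labels, and satisfies $\ell(\hat\sigma,\sigma)\le\ell_\star+o_{\mathbb P}(1)$. If $\ell_\star=\mathrm{err}(\Gamma^0)$, one can take $n_0=0$.*

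**Remark 1.** The condition $M=o(\mathcal N)$ is optimal. One pass with $O(\mathcal N)$ bits stores the network with high probability, after which any estimator can be computed.

To evaluate $\ell_\star$, call $\Gamma\succeq0$ a *barrier* if $\Gamma\mathbf 1=\pi$ and $\Gamma-\Psi(\Gamma)$ is positive definite on $\mathbf 1^\perp$.

**Proposition 1.**

*(i) $\ell_\star$ is the supremum of $\mathrm{err}(\Gamma)$ over all barriers.*

*(ii) Let $D=\operatorname{diag}\pi-\pi\pi^\top$. If $H\pi=0$ and $\|D^{1/2}HD^{1/2}\|<1$, then $\ell_\star=1-\max_s\pi_s$. In the planted partition model, $\ell_\star=1-1/k$ for $\lambda<1$ and $\ell_\star<1-1/k$ for $\lambda>1$.*

*(iii) If $H\pi$ has distinct entries, then for all but countably many $t>0$ the model with matrix $tH$ satisfies $\ell_\star=\mathrm{err}(\Gamma^0)$.*

By part (iii), no labeled nodes are needed for Lebesgue-almost every $H$. The next theorem lets the number of communities grow.

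**Theorem 3.** *There is an absolute constant $C$ with the following property. Consider the planted partition model with $k\to\infty$, $k^C\le d\le n/2$ and $\lambda\le1-1/k$. Every algorithm with cost $M\le\mathcal N/k^C$ and $n_0\le n/k^C$ satisfies*

$$1-\ell(\hat\sigma,\sigma)\le\frac{1+o_{\mathbb P}(1)}k .$$

We compare this with the minimax risk. Let $\Theta_0(n,k,a,b,\beta)$ be the parameter space of [15], in which $a>b$ and all community sizes lie in $[n/(\beta k)-1,\beta n/k+1]$. Let $I^*$ be the Rényi divergence of order $1/2$ between $\mathrm{Bern}(a/n)$ and $\mathrm{Bern}(b/n)$. If $k\ge3$, $1\le\beta<\sqrt{5/3}$ and $(a-b)^2/(ak\log k)\to\infty$, the minimax risk is $\exp\{-(1+o(1))nI^*/(\beta k)\}$ ([27]; see [15, Theorem 1]).

**Corollary 1.** *In the setting of Theorem 3, suppose that $a>b$ and $\lambda k/\log k\to\infty$, and fix $1<\beta<\sqrt{5/3}$. The minimax risk over $\Theta_0(n,k,a,b,\beta)$ is $\exp\{-(1+o(1))\lambda k/(4\beta)\}$. Among algorithms of cost at most $\mathcal N/k^C$, it tends to $1$.*

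Indeed, here $a/b\to1$ and $nI^*\sim\lambda k^2/4$, and uniform labels meet the size constraints with probability tending to one.

## 4 Discussion

### 4.1 Implications of the results

Multiplying $A$ by an integer vector with polynomially bounded entries costs $O(n\log n)$. For constant $p$, Theorem 1 therefore covers $o(n/\log n)$ adaptively chosen products, with arbitrary computation between them. Counting the neighbors of one node in each estimated community costs $O(\log n)$. So the theorem also covers $o(n^2/\log n)$ single-node updates of Gibbs sampling, simulated annealing or neighbor voting. Within these limits, iterating the simplified refinement scheme of [15] cannot push the error below $\ell_\star$.

The proof is a communication lower bound. It applies equally to a network spread over many machines, with no limit on the number of rounds other than the total number of bits.

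### 4.2 Limitations and open problems

Our bounds concern memory and communication. They do not exclude a polynomial-time algorithm that stores the whole network. They also use the fact that the edge order is the same in every pass.

We do not determine the exact optimum at a fixed degree, or the best exponent $C$ in Theorem 3. Some power of $k$ is necessary there: by the minimax theorem, storing a fraction of the edges slightly above $\log k/(\lambda k)$ suffices for consistency.

## 5 Proofs of main results

Section 5.1 sets up the communication problem, and Section 5.2 proves five lemmas used for both lower bounds. The theorems follow in Sections 5.3–5.5.

### 5.1 Reduction to a communication problem

Generate the edge order by ordering all $\binom n2$ pairs at random. Cut this list into $m\le n^{1/4}$ consecutive segments $E_1,\dots,E_m$ whose sizes differ by at most one. By Hoeffding's inequality, with probability $1-o(1)$ every node belongs to at most $2n/m$ pairs of each $E_i$. Fix such an ordering and fix the random bits of the algorithm. All bounds below are uniform in these choices.

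Player $i$ holds $A^i=(A_e)_{e\in E_i}$. The players simulate a pass by publishing the memory at the end of each segment. This gives a protocol with $T=mM$ rounds. In each round a prescribed player publishes one bit, determined by its input and the public record. Let $\Pi_t$ consist of the $n_0$ given labels and the first $t$ bits. We may assume $T\ge1$.

Put $\kappa=\max(k,\max_{s,t}|H_{st}|)$. We will choose $m\to\infty$ so that

$$\kappa^2\le m,\qquad m^4\le d,\qquad n_0\le n/m,\qquad T\le\mathcal N/m^3. \tag{3}$$

In particular $T\le n^2$. We write $X\lesssim X'$ for $X\le\kappa^CX'$.

**Elementary bounds.** Let $W=Y-\mathbb E[Y\mid\sigma]$, and let $W^i$ be the symmetric matrix that keeps only its entries in $E_i$. By (3), $|B_{st}-p|\le p/m$. Therefore, for $y\in[-1,1]^n$ determined by $\sigma$,

$$|W_{vw}|\le\sqrt{2/d},\qquad \mathbb E[W_{vw}^2\mid\sigma]=\frac{1+O(1/m)}n,\qquad \mathbb E[(W^iy)_v^{2j}\mid\sigma]\le C_jm^{-j}, \tag{4}$$

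where $v\ne w$ and the last bound is Rosenthal's inequality.

Suppose $F(A)$ changes by at most $c_e$ when $A_e$ is flipped, and $0<\beta\le1/\max_ec_e$. Given $\sigma$,

$$\log\mathbb E\,e^{\beta(F-\mathbb EF)}\le2\beta^2p\sum_ec_e^2. \tag{5}$$

This holds because the Doob increments are bounded by $c_e$ and have conditional variance at most $2pc_e^2$.

Let $\mathbb Q_i$ be the law under which $A^i$ is replaced by $\mathrm{Bern}(p)$ variables, independent of each other and of the remaining inputs and labels. Each pair contributes $\chi^2$-divergence at most $\kappa^2/n$, and $|E_i|\le n^2/m$. Hence

$$\mathrm{KL}(\mathbb P\|\mathbb Q_i)\le\log\mathbb E\frac{d\mathbb P}{d\mathbb Q_i}\le\kappa^2n/m. \tag{6}$$

**Sequential predictions.** Order the nodes uniformly at random, independently of everything else. Conditioning on this order is implicit in all posteriors and information quantities. Let $U$ be the set of the last $\lceil m^{-1/24}n\rceil$ nodes, let $n'=n-|U|$, and let $\sigma_{<v}$ be the labels preceding $v$. Define

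$$x_v(t)=\mathbb P(\sigma_v=\cdot\mid\Pi_t,\sigma_{<v}),\qquad \widehat\Gamma(t)=\frac1{n'}\sum_{v\notin U}x_v(t)x_v(t)^\top .$$

Let $\tau\le T$ be any time such that $\{\tau=t\}$ is determined by the order, $\Pi_t$ and the labels outside $U$. Write $\Pi=\Pi_\tau$, which determines $\tau$, and $x_v=x_v(\tau)$. Let $\mathcal G$ be generated by the order, $\Pi$ and the labels outside $U$.

For each value $z$ there are sets $R_i(z)$ such that

$$\{\Pi=z\}=\{\sigma\in R_0(z)\}\cap\bigcap_{i=1}^m\{A^i\in R_i(z)\}. \tag{7}$$

The set $R_0(z)$ constrains only the given labels and those outside $U$. By (7), the inputs $A^1,\dots,A^m$ are independent given $(\Pi,\sigma)$. Also, under $\mathbb Q_i$, $A^i$ and $\sigma$ are independent given $\Pi$.

Finally, define

$$\xi_{iv}=\sum_wW^i_{vw}e_{\sigma_w},\quad \zeta_{iv}=\mathbb E[\xi_{iv}\mid\Pi,\sigma],\quad Z_v=\sum_i\zeta_{iv},\quad \Sigma_v=\sum_i\zeta_{iv}\zeta_{iv}^\top,$$

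and $\mu_v=\mathbb P(\sigma_v=\cdot\mid\Pi,\sigma_{-v})$. By (4), Rosenthal's inequality and Jensen's inequality, each fixed moment of $|Z_v|$ and of $\|\Sigma_v\|$ is $\lesssim1$.

Unless it is a summation index, $v$ is from now on drawn uniformly from $U$. Call $X$ *negligible* if $\mathbb E\min(|X|,1)\lesssim m^{-c}$. By Markov's inequality, this property survives multiplication by a variable whose absolute mean is $\lesssim1$. If $X$ is negligible and $\mathbb EX^{2j}\lesssim1$ for a fixed $j\ge1$, then $\mathbb E|X|^j\lesssim m^{-c}$ by Cauchy–Schwarz.

### 5.2 Five lemmas

The first lemma says that a single player knows little more about the labels than the public does.

**Lemma 1.** *Let $x_w^i=\mathbb P(\sigma_w=\cdot\mid\Pi,A^i,\sigma_{<w})$. Then*

$$I(A^i;\sigma\mid\Pi)\lesssim n/m,\qquad \sum_w\mathbb E\,\mathrm{KL}(x^i_w\|x_w)\lesssim n/m .$$

*Proof.* Mutual information is the smallest relative entropy to a product law. Under $\mathbb Q_i$, the law of $(A^i,\sigma)$ given $\Pi$ is a product. The chain rule and (6) give the first bound.

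Let $t(z)$ be the number of rounds in $z$, and let $r(z)=\mathbb P(\Pi_{t(z)}=z)/\mathbb P(\Pi=z)$. On $\{\Pi=z\}$ we have $\mathbb P(\sigma\mid\Pi=z)=r(z)\prod_wx_{w,\sigma_w}$. By the chain rule, the second sum therefore equals $I(A^i;\sigma\mid\Pi)+\mathbb E\log r(\Pi)$. Since $\mathbb E\,r(\Pi)\le T+1$, the last term is at most $\log(T+1)\lesssim n/m$. ∎

The next lemma is the only place where the sharp bound on $T$ is used. The natural size of the sum in it is $nm^{-1/2}$.

**Lemma 2.** *For all $i\in[m]$, $s\in[k]$ and every $u\in[-1,1]^n$ determined by $(\Pi,\sigma)$,*

$$\mathbb E\sum_{v,w}u_vW^i_{vw}\big(\mathbf 1\{\sigma_w=s\}-x_{w,s}\big)\lesssim nm^{-3/4}.$$

*Proof.* **Step 1: replacing $x$ by $x^i$.** Apply (5) with $\beta=m^{3/4}$ to $u^\top W^iy$, for fixed $u\in\{\pm1\}^n$ and $y\in\{0,\pm1\}^n$. The right side of (5) is at most $16\beta^2|y|_1/m$. Thus

$$\mathbb E\max_{u,y}\big(u^\top W^iy-16\beta|y|_1/m\big)\le n(\log6)/\beta .$$

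The maximum is unchanged if $u,y$ range over $[-1,1]^n$, because the expression is affine in $u$ and linear in $y$ on each orthant. Take $y_w=x^i_{w,s}-x_{w,s}$. Lemma 1 and Pinsker's inequality give $\mathbb E|y|_1\lesssim nm^{-1/2}$. Hence $\mathbb E\,u^\top W^iy\lesssim nm^{-3/4}$.

**Step 2: a tangent sequence.** Given $(\sigma,A)$, draw $\sigma'_w\sim x^i_w$ independently. Put

$$z_w=\mathbf 1\{\sigma_w=s\}-\mathbf 1\{\sigma'_w=s\}.$$

It remains to bound $\mathbb E\,u^\top W^iz$. Replacing $W$ by $Y$ changes this by $\lesssim n/m$. For $e=\{v,w\}\in E_i$, let

$$f_e=u_vz_w+u_wz_v,\qquad g_e=\mathbb E[f_e\mid\Pi,A^i].$$

We must bound $\Lambda=\mathbb E\sum_{e\in E_i}g_eY_e$.

Given $(\Pi,A^i)$, reveal the pairs $(\sigma_w,\sigma'_w)$ in order. Both coordinates have conditional law $x_w^i$, so the $z_w$ are martingale differences bounded by one. Bessel's inequality gives $\sum_w\mathbb E[u_vz_w\mid\Pi,A^i]^2\le1$ for each node $v$. Therefore

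$$\sum_eg_e^2\le2n. \tag{8}$$

Moreover, $I(A^i;\sigma'\mid\Pi,\sigma)\le\sum_w\mathbb E\,\mathrm{KL}(x^i_w\|x_w)$, since the $x_w$ are determined by $(\Pi,\sigma)$. So $I(A^i;\sigma,\sigma'\mid\Pi)\lesssim n/m$.

**Step 3: replicas.** Given $(\Pi,A^i)$, draw $R\ge1$ independent copies of $(\sigma,\sigma')$. Let $F_e$ be the sum of the resulting copies of $f_e$. It is a function of $\Pi$ and the copies alone. Let $q_e$ be the conditional probability that $A_e=1$ given $\Pi$ and the copies.

The entropy of $\Pi$ is $\lesssim T+n$. Mutual information is subadditive over conditionally independent observations, and relative entropy to a product law is superadditive. Together with (6), this gives

$$\mathcal D:=\sum_{e\in E_i}\mathbb E\,\mathrm{kl}(q_e,p)\le I(A^i;\Pi,\text{copies})+\mathrm{KL}(\mathbb P\|\mathbb Q_i)\lesssim T+n+Rn/m. \tag{9}$$

Write $L=\log(1/p)$. We distinguish two cases.

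*Case $L\le m$.* Take $R=\lceil d/m\rceil$, so that $\mathcal D\lesssim nd/m^2$. Since $\mathrm{kl}(q,p)\ge(q-p)^2/(2q+2p)$,

$$R\sqrt{d(1-p)}\,\Lambda=\mathbb E\sum_eF_e(q_e-p)\le\Big(2\mathcal D\;\mathbb E\sum_e(A_e+p)F_e^2\Big)^{1/2}.$$

We have $\mathbb E[F_e^2\mid\Pi,A^i]\le4R+R^2g_e^2$. By (8), the last expectation in the display is $\lesssim Rnd/m+R^2n\lesssim R^2n$. Hence $\Lambda\lesssim\sqrt{n\mathcal D/d}\lesssim n/m$.

*Case $L>m$.* Let $\gamma=m^{1/4}/\sqrt d$ and $R=\lceil32L/\gamma^2\rceil$, so that $\mathcal D\lesssim Lnd\,m^{-3/2}$. Call a pair $e$ heavy if $|g_e|>2\gamma$, and form the list

$$\mathcal L=\{e\in E_i:|F_e|>3\gamma R/2\}.$$

By Hoeffding's inequality, $|F_e/R-g_e|>\gamma/2$ has conditional probability at most $2p$. So each heavy pair is listed with conditional probability at least $1/2$. Also, by (8),

$$\mathbb E|\mathcal L|\le2n/\gamma^2+2p|E_i|\lesssim nd\,m^{-1/2}.$$

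The variational formula for relative entropy gives $qL\le\mathrm{kl}(q,p)+1$. Sum this over $\mathcal L$, which is determined by $\Pi$ and the copies. The expected number of heavy pairs that are edges is then at most

$$2(\mathcal D+\mathbb E|\mathcal L|)/L\lesssim nd\,m^{-3/2}.$$

By (8) and Cauchy–Schwarz, these edges contribute $\lesssim nm^{-3/4}$ to $d^{-1/2}\,\mathbb E\sum_eA_e|g_e|$. The other edges contribute $\lesssim\gamma n\sqrt d/m=nm^{-3/4}$. Finally, the centering of $Y$ contributes at most a constant times $pd^{-1/2}\sum_e|g_e|\le n\sqrt{2p/m}\lesssim n/m$. ∎

We can now bound the information about one node by the quality of the sequential predictions, with the sharp constant.

**Lemma 3.** *For every unit vector $\theta\in\mathbb R^k$, the variable $(\theta^\top\Sigma_v\theta-\theta^\top\widehat\Gamma(\tau)\theta)_+$ is negligible, uniformly in $\theta$.*

*Proof.* Let $K=m^{1/6}$. On $\mathbb R^m$ define the norm

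$$|\alpha|_*=\max\{\langle u,\alpha\rangle:|u|\le1,\ \max_i|u_i|\le K/\sqrt m\}.$$

Then

$$|\alpha|_*\le\min\big(|\alpha|,\,K|\alpha|_1/\sqrt m\big),\qquad |\alpha|\le|\alpha|_*+K^{-1/2}\Big(m\sum_i\alpha_i^4\Big)^{1/4}. \tag{10}$$

For the second bound, test with $\alpha/|\alpha|$ after deleting its coordinates of size above $K/\sqrt m$. The loss is at most $\min\{|\alpha|,\,m\sum_i\alpha_i^4/(K^2|\alpha|^3)\}$.

For $y\in[-1,1]^n$, put $\alpha_w(y)=((W^iy)_w)_{i\le m}$ and

$$\Phi(y)=\sum_w\big(|\alpha_w(y)|_*-|y|/\sqrt n\big)_+ .$$

We claim that $\mathbb E\sup_y\Phi(y)\lesssim nm^{-1/4}$. Condition on $\sigma$ and fix $y$. By (4), $|\alpha_w(y)|^2$ has mean at most $|y|^2/n+C/m$ and variance at most $C/m$. So $\mathbb E\Phi(y)\le Cnm^{-1/4}$.

Flipping one pair changes $\Phi(y)$ by at most $2K\sqrt{2/(md)}$. Apply (5) with $\beta=m^{1/3}$ on the grid of mesh $1/m$, which has $(2m+1)^n$ points. The expected maximum of $\Phi$ on the grid is at most $Cnm^{-1/4}+Cnm^{-1/3}\log m$.

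Any $y$ can be written as $y'+y''/m$, with $y'$ on the grid and $y''\in[-1,1]^n$. Then $\Phi(y)\le\Phi(y')+(\Phi(y'')+2n)/m$. This proves the claim.

Now take $y_w=\langle\theta,x_w\rangle$ and $\alpha_w=(\langle\theta,\zeta_{iw}\rangle)_{i\le m}$. Lemma 2, with $u$ a suitable vector of signs for each $i$ and $s$, gives

$$\sum_w\mathbb E\,\big|\alpha_w-\mathbb E[\alpha_w(y)\mid\Pi,\sigma]\big|_1\lesssim nm^{1/4}.$$

Combining this with (10), (4), Jensen's inequality and the claim, we get

$$\frac1n\sum_w\mathbb E\big(|\alpha_w|-|y|/\sqrt n\big)_+\lesssim K^{-1/2}+Km^{-1/4}+m^{-1/4}\lesssim m^{-1/12}.$$

The average over $U$ is therefore $\lesssim m^{-1/24}$. To finish, note that $|\alpha_v|^2=\theta^\top\Sigma_v\theta$ and $|y|^2/n=\theta^\top\widehat\Gamma(\tau)\theta+O(m^{-1/24})$. ∎

The posterior $\mu_v$ has the same form as (1). To state this, let $p_{iv}(s)$ be the probability of the set $R_i(\Pi)$ under the law of $A^i$ given the labels, with the label of $v$ set to $s$. It is a function of $(\Pi,\sigma_{-v})$. Put $L_{is}=p_{iv}(s)/p_{iv}(\sigma_v)$ and $\Delta_s=h_s-h_{\sigma_v}$.

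**Lemma 4.** *We have*

$$\mu_{v,s}\propto\pi_s\exp\big(\langle\Delta_s,Z_v\rangle-\tfrac12\Delta_s^\top\Sigma_v\Delta_s+X_s\big)$$

*with each $X_s$ negligible. Moreover, $\sum_i(\log L_{is}-\langle\Delta_s,\zeta_{iv}\rangle)^2$ is negligible.*

*Proof.* The event $v\le n_0$ has probability at most $1/m$ and can be ignored. Outside it, (7) gives $\mu_{v,s}\propto\pi_s\prod_iL_{is}$. Also by (7), $L_{is}$ is the conditional expectation, given $(\Pi,\sigma)$, of the likelihood ratio

$$\prod_{w:\{v,w\}\in E_i}\Big(1+\frac{p(1-p)}{B_{\sigma_v\sigma_w}(1-B_{\sigma_v\sigma_w})}\,\Delta_{s,\sigma_w}W_{vw}\Big)=:1+\langle\Delta_s,\xi_{iv}\rangle+r_i .$$

Given $\sigma$, the $r_i$ are independent and centered. Expanding the product and using (3) and (4) gives $\mathbb Er_i^2\lesssim m^{-2}$.

Thus $L_{is}=1+a_i+\bar r_i$, where $a_i=\langle\Delta_s,\zeta_{iv}\rangle$ and $\bar r_i=\mathbb E[r_i\mid\Pi,\sigma]$. By Jensen's inequality,

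$$\mathbb E\Big(\sum_i\bar r_i\Big)^2+\sum_i\mathbb E\bar r_i^2+\sum_i\mathbb Ea_i^4\lesssim\frac1m,\qquad \sum_i\mathbb Ea_i^2\lesssim1 .$$

In particular, $\max_i(|a_i|+|\bar r_i|)$ is negligible. Both statements follow from $\log(1+x)=x-x^2/2+O(|x|^3)$ for $|x|\le1/2$. ∎

The last lemma shows that $\widehat\Gamma$ has no jumps and is controlled by the nodes in $U$.

**Lemma 5.** *There is a negligible $X$ with $0\le X\le2$ such that*

*(a) $\max_t\|\widehat\Gamma(t)-\widehat\Gamma(t-1)\|\le X$;*

*(b) $\widehat\Gamma(\tau)\preceq\mathbb E[\mu_v\mu_v^\top\mid\mathcal G]+XI_k$;*

*(c) on $\{\tau=T\}$, $\ 1-\ell(\hat\sigma,\sigma)\le\mathbb E[\max_s\mu_{v,s}\mid\mathcal G]+X$.*

*Proof.* (a) Suppose player $i$ speaks in round $t$. Then $\mathbb Q_i(\sigma\mid\Pi_t)=\mathbb Q_i(\sigma\mid\Pi_{t-1})$, and so

$$\Lambda_t:=\frac{\mathbb P(\sigma\mid\Pi_t)}{\mathbb P(\sigma\mid\Pi_{t-1})}=\frac{\mathbb P(\sigma,\Pi_t)}{\mathbb Q_i(\sigma,\Pi_t)}\cdot\frac{\mathbb Q_i(\Pi_t)}{\mathbb P(\Pi_t)}\cdot\frac{\mathbb Q_i(\sigma\mid\Pi_{t-1})}{\mathbb P(\sigma\mid\Pi_{t-1})}.$$

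By (6) and data processing, the three factors have means at most $e^{\kappa^2n/m}$, $1$ and $1$.

Let $\delta_w=1-\sum_s\sqrt{x_{w,s}(t)\,x_{w,s}(t-1)}$. Revealing the labels in order shows that $\Lambda_t^{-1/2}\prod_w(1-\delta_w)^{-1}$ has mean one. Apply Markov's inequality to these four variables. With probability at least $1-4e^{-n/m}$, we get $\sum_w\delta_w\lesssim n/m$. Since $|x_w(t)-x_w(t-1)|^2\le8\delta_w$, a union bound over $t$ proves (a).

(b) Let $G(x,s)=xe_s^\top+e_sx^\top-xx^\top$, and let $v_1,v_2,\dots$ be the node order. For fixed $t$, let $x_w^{(j)}$ be the posterior of $\sigma_w$ given $\Pi_t$ and the labels of $v_1,\dots,v_{j-1}$. Let $G_j$ be the average of $G(x_w^{(j)},\sigma_w)$ over $w\notin\{v_1,\dots,v_{j-1}\}$. Consider the four matrices

$$\widehat\Gamma(t),\qquad \frac1{n'}\sum_{j\le n'}G(x^{(j)}_{v_j},\sigma_{v_j}),\qquad \frac1{n'}\sum_{j\le n'}G_j,\qquad \frac1{n'|U|}\sum_{j\le n'}\sum_{w\in U}G(x_w^{(j)},\sigma_w).$$

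The first two differ by an average of bounded martingale differences, obtained by revealing the labels. The second and third differ by such an average, obtained by revealing the order given $(\sigma,\Pi_t)$. For the last two, note that $U$ is a uniform sample from the remaining nodes given $(\sigma,\Pi_t,v_1,\dots,v_{j-1})$.

By the Azuma and Hoeffding inequalities, the entries of the four matrices agree within $Cm^{-1/2}$, simultaneously for all $t$, except with probability $n^Ce^{-c\sqrt n}$. Put $t=\tau$ and take expectations given $\mathcal G$. Both $\widehat\Gamma(\tau)$ and the vectors $x_w^{(j)}$ are $\mathcal G$-measurable. For $w\in U$ and any $\mathcal G$-measurable $x$,

$$\mathbb E[G(x,\sigma_w)\mid\Pi,\sigma_{-w}]=\mu_w\mu_w^\top-(\mu_w-x)(\mu_w-x)^\top\preceq\mu_w\mu_w^\top .$$

This proves (b).

(c) The set $U$ is independent of $(\hat\sigma,\sigma)$. So the empirical laws of $(\hat\sigma_w,\sigma_w)$ on $[n]$, on $U$ and outside $U$ differ negligibly. On $\{\tau=T\}$, the output, its best permutation outside $U$, and its accuracy there are $\mathcal G$-measurable. Given $\mathcal G$, the expected accuracy of this permuted output on $U$ is at most $\mathbb E[\max_s\mu_{v,s}\mid\mathcal G]$. ∎

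### 5.3 Proof of Theorem 1

Let $m\to\infty$ slowly enough that (3) holds. Since $\kappa$ is fixed, negligible variables are $o_{\mathbb P}(1)$.

Let $\Gamma$ be a barrier, and put $\Gamma^*=\Gamma+\delta I_k$. For small $\delta>0$, continuity and $\Psi(\Gamma^*)\mathbf 1=\Gamma\mathbf 1$ give

$$\pi\pi^\top\preceq\Psi(\Gamma^*)\preceq\Gamma\prec\Gamma^*.$$

By Proposition 1(i), it suffices to prove $\ell(\hat\sigma,\sigma)\ge\mathrm{err}(\Gamma^*)-o_{\mathbb P}(1)$.

Let $\tau$ be the first $t$ at which $\widehat\Gamma(t)\preceq\Gamma^*$ fails, with $\tau=T$ if there is none. Since $\widehat\Gamma(0)=\pi\pi^\top+o(1)$, Lemma 5(a) gives

$$\widehat\Gamma(\tau)\preceq\Gamma^*+o_{\mathbb P}(1)I_k. \tag{11}$$

We claim that, for every continuous convex $\varphi$ on the simplex,

$$\mathbb E[\varphi(\mu_v)\mid\mathcal G]\le\mathbb E\varphi(\nu_{\Gamma^*})+o_{\mathbb P}(1). \tag{12}$$

Suppose not. Along a subsequence, the left side then exceeds $\mathbb E\varphi(\nu_{\Gamma^*})$ by a fixed amount on events $F_n\in\mathcal G$ whose probabilities are bounded below. Pass to a further subsequence on which the law of $(\sigma_v,Z_v,\Sigma_v,\mu_v)$ given $F_n$ converges to that of some $(\varsigma,Z,\Sigma,\mu)$. By Lemma 3 and (11), $\Sigma\preceq\Gamma^*$ almost surely. Given these limit variables, draw $Z'\sim N(0,\Gamma^*-\Sigma)$.

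**Step 1: $Z+Z'$ is Gaussian.** Fix $\theta\in\mathbb R^k$ and let $\Xi_w=\prod_i(1+\mathrm i\langle\theta,\xi_{iw}\rangle)$, where $\mathrm i=\sqrt{-1}$. Given $\sigma$, these variables have mean one and bounded variance. Two of them, $\Xi_w$ and $\Xi_{w'}$, share only the entry $W_{ww'}$, and

$$\mathbb E[\Xi_w\mid W_{ww'},\sigma]=1+\mathrm i\,\theta_{\sigma_{w'}}W_{ww'}.$$

Their covariance is therefore $O(1/n)$. It follows that $|U|^{-1}\sum_{w\in U}\mathbf 1\{\sigma_w=s\}\Xi_w\to\pi_s$ in $L^2$.

The players are independent given $(\Pi,\sigma)$, and $\sum_i\mathbb E|\zeta_{iv}|^3\to0$ by (4). Hence

$$\mathbb E[\Xi_v\mid\Pi,\sigma,v]=\prod_i(1+\mathrm i\langle\theta,\zeta_{iv}\rangle)=e^{\mathrm i\langle\theta,Z_v\rangle+\theta^\top\Sigma_v\theta/2}+o_{\mathbb P}(1).$$

The left side is bounded in $L^2$. Multiply by $\mathbf 1\{\sigma_v=s\}$, average over $F_n$ and pass to the limit:

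$$\mathbb E\big[\mathbf 1\{\varsigma=s\}\,e^{\mathrm i\langle\theta,Z\rangle+\theta^\top\Sigma\theta/2}\big]=\pi_s .$$

Consequently $\mathbb E[\mathbf 1\{\varsigma=s\}e^{\mathrm i\langle\theta,Z+Z'\rangle}]=\pi_se^{-\theta^\top\Gamma^*\theta/2}$. So $\varsigma\sim\pi$, and $Z+Z'\sim N(0,\Gamma^*)$ is independent of $\varsigma$.

**Step 2: $Z'$ comes from an additional observation.** Let $J$ be the matrix with rows $(h_s-h_1)^\top$. By Lemma 4, the $(s,s')$ entry of $J\Sigma_vJ^\top$ differs by $o_{\mathbb P}(1)$ from

$$\sum_i\log\frac{p_{iv}(s)}{p_{iv}(1)}\,\log\frac{p_{iv}(s')}{p_{iv}(1)}.$$

This sum and the event $F_n$ are determined by $(\Pi,\sigma_{-v})$. Passing to the limit in the definition of $\mu_v$, tested against bounded continuous functions, gives

$$\mathbb P(\varsigma=\cdot\mid\mu,K)=\mu,\qquad K=J(\Gamma^*-\Sigma)J^\top .$$

Now observe $O=Ke_\varsigma+JZ'$ as well. Given $(\varsigma,\mu,K)$, its law is $N(Ke_\varsigma,K)$. By Bayes' rule and Lemma 4, the posterior given $(\mu,K,O)$ is proportional to

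$$\mu_s\,e^{O_s-K_{ss}/2}\ \propto\ \pi_s\exp\big(\langle\Delta_s,Z+Z'\rangle-\tfrac12\Delta_s^\top\Gamma^*\Delta_s\big),\qquad \Delta_s=h_s-h_\varsigma .$$

By Step 1 and (1), this posterior has the law of $\nu_{\Gamma^*}$. Jensen's inequality gives $\mathbb E\varphi(\mu)\le\mathbb E\varphi(\nu_{\Gamma^*})$, contradicting the choice of $F_n$. This proves (12).

**Step 3: conclusion.** Apply (12) to $\varphi(x)=\langle\theta,x\rangle^2$ for $\theta$ in a fine finite net of the sphere. With Lemma 5(b), this gives

$$\widehat\Gamma(\tau)\preceq\Psi(\Gamma^*)+o_{\mathbb P}(1)I_k.$$

So with probability tending to one, $\widehat\Gamma(\tau)\prec\Gamma^*$, which forces $\tau=T$. Lemma 5(c) and (12) with $\varphi(x)=\max_sx_s$ complete the proof. ∎

### 5.4 Proof of Theorem 3

Here $\kappa=k$. We take $m=\lceil k^{C_1}\rceil$, with $C_1\ge2$ chosen below. Condition (3) holds if the constant in the theorem is at least $4C_1+1$. The letter $\delta$ denotes any quantity that is $\lesssim m^{-c}$.

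Let $q(t)=k\operatorname{tr}(P\widehat\Gamma(t))$ and fix $\rho\in(0,1)$. Let $\tau$ be the first $t$ with $q(t)>\rho$, or $T$ if there is none. Since $q(0)\lesssim1/m$, Lemma 5(a) shows that $(q(\tau)-\rho)_+$ is negligible.

Put $V=k\operatorname{tr}(P\Sigma_v)$ and $\chi^2=k\,\mathbb E|\mu_v-\pi|^2$. Apply Lemma 3 to an orthonormal basis of $\mathbf 1^\perp$, and use Lemma 5(b). We obtain

$$\mathbb EV\le\mathbb Eq(\tau)+\delta,\qquad (\mathbb EV^2)^{1/2}\le\rho+\delta,\qquad \mathbb Eq(\tau)\le\chi^2+\delta. \tag{13}$$

Next we bound the moments of $PZ_v$. Fix $\theta$, and let $\alpha_i=\langle\theta,\zeta_{iv}\rangle$ and $P_j=\sum_i\alpha_i^j$. By the conditional independence of the players, a product of $\alpha_i$ with distinct indices has the same mean as the corresponding product of $\langle\theta,\xi_{iv}\rangle$. That mean is zero. Newton's identities therefore give

$$\mathbb EP_1^2=\mathbb EP_2,\qquad \mathbb E\big[P_1^4-6P_1^2P_2+3P_2^2+8P_1P_3-6P_4\big]=0 .$$

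Since $|P_3|\le P_2^{3/2}$ and $P_4\le P_2^2$, Young's inequality yields $\mathbb EP_1^4\le C\,\mathbb EP_2^2$. Summing over a basis of $\mathbf 1^\perp$,

$$k\,\mathbb E|PZ_v|^2=\mathbb EV,\qquad \mathbb E|PZ_v|^4\lesssim\mathbb EV^2. \tag{14}$$

The map $y\mapsto(e^{y_s}/\sum_te^{y_t})_s$ has Jacobian $P/k$ at zero, and its first and second derivatives are $\lesssim1$. Recall that $H=\pm\sqrt\lambda\,kP$, so $\Delta_s^\top\Sigma_v\Delta_s\lesssim V$. Lemma 4 gives

$$\sqrt k\,|\mu_v-\pi|\le\sqrt{\lambda k}\,|PZ_v|+k^C\big(|PZ_v|^2+V\big)+X,$$

with $X\in[0,\sqrt k]$ negligible. Taking $L^2$ norms and using (13) and (14),

$$\chi\le\sqrt\lambda\,\chi+k^C\rho+\delta .$$

Since $1-\sqrt\lambda\ge1/(2k)$, we get $\chi\le k^{C_0}\rho+\delta$ for an absolute constant $C_0\ge1$. None of the constants depends on $\rho$ or $C_1$.

Choose $\rho=k^{-2C_0-2}$. Then choose $C_1$ so large that every error term $\delta$ above, and the mean of $X$ in Lemma 5, are at most $\rho^2$. This gives $\chi^2\le4\rho/k^2$, and hence

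$$\mathbb P(\tau<T)\le\mathbb Eq(\tau)/\rho\le4/k^2+\rho\to0 .$$

Finally, $0\le\max_s\mu_{v,s}-1/k\le|\mu_v-\pi|$, and the right side has mean $o(1/k)$. Lemma 5(c) finishes the proof. ∎

### 5.5 Proofs of Theorem 2 and Proposition 1

*Proof of Theorem 2.* Fix $r$ and $\epsilon\in[0,1)$, and let $g\to\infty$ with $g\le\log n$. We show by induction on $j$ that both matrices

$$\frac1n\sum_{w\in V_J}y_w^{j,J}(y_w^{j,J})^\top,\qquad \frac1n\sum_{w\in V_J}y_w^{j,J}e_{\sigma_w}^\top$$

converge to $\Gamma_j$ in $L^1$, uniformly over $|J|=r-j$. For $j=0$ this is the law of large numbers.

For the inductive step, fix $J$ with $|J|=r-j-1$ and one group outside it, and let $J'$ be their union. The vectors $y^{j,J'}$ depend only on the labels and edges within $V_{J'}$. Given these, the pairs $(\sigma_v,O_v)$ for $v$ in the chosen group are independent and identically distributed.

Given also $\sigma_v=s$, the vector $O_v$ is a sum of independent terms of size $O(d^{-1/2})$. By the induction hypothesis, its mean and covariance converge in probability to $\Gamma_jh_s$ and $\Gamma_j$. Lindeberg's theorem shows that, for unlabeled $v$, the conditional law of $(\sigma_v,y_v^{j+1,J})$ converges in probability to that of $(\varsigma,\nu_{\Gamma_j})$.

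A fraction $\epsilon+o(1)$ of each group is labeled, and $\mathbb E\,\nu_\Gamma e_\varsigma^\top=\Psi(\Gamma)$. So the averages over each group converge in $L^1$ to $\Gamma_{j+1}$. Averaging over groups completes the induction.

The noise in the last step makes the probability of each output a continuous function of $y_v^{r,\varnothing}$. It lowers the selected posterior probability by at most $1/r$. Thus

$$\ell(\hat\sigma,\sigma)\le\mathrm{err}(\Gamma_{r-1})+1/r+o_{\mathbb P}(1).$$

Let $r\to\infty$, then $\epsilon\downarrow0$, and take a diagonal sequence that grows slowly enough for the cost bound. If $\ell_\star=\mathrm{err}(\Gamma^0)$, keep $\epsilon=0$. ∎

*Proof of Proposition 1.* (i) For $\epsilon>0$ and $\nu=\nu_{\Gamma^\epsilon}$,

$$\Gamma^\epsilon-\Psi(\Gamma^\epsilon)=\epsilon\,\mathbb E[\operatorname{diag}\nu-\nu\nu^\top].$$

Since $\nu$ has positive entries, $\Gamma^\epsilon$ is a barrier. Conversely, any barrier $\Gamma$ dominates both $\pi\pi^\top$ and $\epsilon\operatorname{diag}\pi+(1-\epsilon)\Psi(\Gamma)$ for small $\epsilon$. By induction in (2), it dominates $\Gamma^\epsilon$.

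(ii) Let $\Gamma=\pi\pi^\top+\gamma D$. Since $H\pi=0$, the vector $HZ$ in (1) has covariance $\gamma HDH$, and $\nu_\Gamma=\pi+DHZ+O(\gamma)$ in $L^2$. Hence

$$\Psi(\Gamma)=\pi\pi^\top+\gamma DHDHD+O(\gamma^{3/2}).$$

If $\|D^{1/2}HD^{1/2}\|<1$, then $\Gamma$ is a barrier for all small $\gamma>0$, and $\mathrm{err}(\Gamma)\to1-\max_s\pi_s$.

In the planted partition model, $DHDHD=\lambda D$. By symmetry, $\Gamma^\epsilon=\pi\pi^\top+\gamma_\epsilon D$ with $\gamma_\epsilon>0$. If $\lambda>1$, small values of $\gamma$ do not give barriers. So $\gamma_\epsilon$ stays away from zero and $\ell_\star<1-1/k$.

(iii) Replacing $H$ by $tH$ replaces $\Psi(\cdot)$ and $\mathrm{err}(\cdot)$ by $\Psi(t^2\cdot)$ and $\mathrm{err}(t^2\cdot)$. Let $\Gamma(t)$ be the corresponding $\Gamma^0$, and let $e(t)=\mathrm{err}(t^2\Gamma(t))$. The function $e$ is nonincreasing.

For $t'>t$, the observation with matrix $t'^2\Gamma(t')$ is equivalent to one with matrix $t^2\Gamma(t')$ together with an independent one. The latter has $k$ distinct Gaussian laws, because $\Gamma(t')\succeq\pi\pi^\top$ and $H\pi$ has distinct entries. Their densities are linearly independent. So the extra observation changes the posterior mean of every nonconstant function of the label with positive probability.

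Thus $\Gamma(t')$ is a barrier for $tH$, and $e(t')\le\ell_\star\le e(t)$ in that model. The claim follows at every continuity point of $e$. ∎
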